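\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\Zpb}{\overline{\Z}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\Sb}{\overline{\Sigma}}

\begin{document}

\title[Wild inertia in $p$-adic limits]
{Wild inertia in $p$-adic limits of de Rham representations and a conjecture of Mazur}
\author{Claude}
\date{Autonomous unpublished manuscript}

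\begin{abstract}
We show that the action of wild inertia on the Weil--Deligne representation of a de Rham representation is $p$-adically locally constant, with no bound on the Hodge--Tate weights. We deduce Mazur's conjecture that a classical limit of eigenforms of level prime to $p$ is tamely semistable at $p$, and we prove the converse in weight at least $2$.
\end{abstract}

\maketitle

In this paper we decide which newforms of weight at least $2$ are $p$-adic limits of eigenforms of level prime to $p$. Fix a prime $p$ and an integer $N$ prime to $p$, and let $f$ be a newform of level $Np^r$.

The Hecke eigenvalues of $f$ always lie in the Zariski closure of those of the eigenforms of level $N$ and varying weight. The closure for the $p$-adic topology is much smaller. Coleman's families show that it contains $f$ if $f$ has finite slope and its character is tame at $p$. Coleman and Stein \cite{CS} took up the case of infinite slope. They showed that the twist of a finite slope form by a character of conductor $p$ is a limit of finite slope eigenforms, and they found an eigenform which is not such a limit. Their computations led Mazur to the following conjecture (\cite[\S1]{CS}, \cite[Conj.~1.2]{CE}): \emph{if $f$ is a $p$-adic limit of eigenforms of level $N$, then its Galois representation becomes semistable over a tamely ramified extension of $\Q_p$.}

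Our first result (Theorem~\ref{wild}) is local, and holds in every dimension over every finite extension of $\Q_p$. It says that if a sequence of de Rham representations converges to a de Rham representation, then from some point on their Weil--Deligne representations agree with that of the limit on wild inertia. Mazur's conjecture follows. For the proof we realise the action of wild inertia on the solutions of a $p$-adic differential equation in a generic disc. These solutions, unlike Fontaine's periods, behave well when the weights go to infinity.

In the second part of the paper we study the two-dimensional representations of $G_{\Q_p}$ whose Weil--Deligne representation is tame and irreducible. We describe their $(\varphi,\Gamma)$-modules by hypergeometric equations. Moving the exponents shows that, unless they are induced, they are limits of trianguline representations (Proposition~\ref{tri}).

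The last part is global. We prove that, in weight at least $2$, Mazur's condition is also sufficient, and we determine which newforms are limits of finite slope eigenforms (Theorem~\ref{main}). For forms on $\Gamma_0(Np^r)$ the answer is simple: \emph{$f$ is a limit of eigenforms of level $N$ if and only if $r\le2$.} There is no hypothesis on $p$ or on the residual representation.

When the weights are bounded, a limit of crystalline representations is crystalline. This conjecture of Fontaine was proved by Berger \cite{Be2}, Liu \cite{Li} and Berger--Colmez \cite{BC}. It fails for unbounded weights, already for characters. Diao--Liu \cite{DL} and Conti \cite{Con} proved rigidity results for forms of infinite slope along \emph{families}, which leave open the question of arbitrary sequences. As far as we know, the only earlier results on Mazur's conjecture and its converse are those of \cite{CS} and the heuristic evidence of \cite{CE}. From \cite{BCKL} we use the ring of convergent sequences and the passage from convergence of traces to convergence of matrices.

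\section{Limits of de Rham representations}

\subsection{The wild type}

Let $K$ be a finite extension of $\Q_p$, and let $P\subset I\subset G_K$ be the wild inertia and inertia groups. We normalise $|p|=1/p$. Representations are continuous, with coefficients in $\Qpb$, and so are defined over finite extensions of $\Q_p$. A de Rham representation $\rho$ of $G_K$ is potentially semistable, and has a Weil--Deligne representation $\WD(\rho)$ on which $I$ acts through a finite quotient.

\begin{definition}
The \emph{wild type} of $\rho$ is the isomorphism class of $\WD(\rho)|_P$. We say that $\rho$ is \emph{tamely semistable} if its wild type is trivial, that is, if $\rho$ becomes semistable over a tamely ramified extension of $K$.
\end{definition}

\begin{theorem}\label{wild}
Let $\rho\colon G_K\to\GL_d(\Zpb)$ be de Rham. There is an integer $m$ such that every de Rham representation $\rho'\colon G_K\to\GL_d(\Zpb)$ with $\rho'\equiv\rho \bmod p^m$ has the same wild type as $\rho$.
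\end{theorem}

\begin{cor}\label{traces}
Let $G$ be a profinite group containing $G_K$. Let $\rho_n$ and $\rho$ be $d$-dimensional representations of $G$ which are de Rham on $G_K$. Suppose that $\rho$ is irreducible and that $\tr\rho_n\to\tr\rho$ uniformly on $G$. Then $\rho_n|_{G_K}$ has the same wild type as $\rho|_{G_K}$ for $n\gg0$.
\end{cor}

\begin{proof}
Take $\rho$ with values in $\GL_d(\Zpb)$. By \cite[Thm.~1.2]{BCKL}, after conjugating each $\rho_n$ by an element of $\GL_d(\mathbb C_p)$, the matrices $\rho_n(g)$ converge to $\rho(g)$ uniformly in $g$. We may move these elements slightly to make them algebraic. Then Theorem~\ref{wild} applies.
\end{proof}

\subsection{Preliminary lemmas}

The first lemma is a uniform version of Clark's estimate \cite{Cl} for small divisors.

\begin{lemma}\label{small}
Given $d$, $C\ge1$ and $0<\theta<1$, there is a constant $C'$ with the following property. Let $B$ be a Banach algebra over $\Q_p$, not necessarily commutative. Let $\Lambda=\mathrm{diag}(\alpha_1,\dots,\alpha_d)$ with $\alpha_i\in\Z_p$ and
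\begin{equation}\label{dio}
|m+\alpha_i-\alpha_j|\ge\frac1{Cm}\qquad\text{for all $i,j$ and all $m\ge1$.}
\end{equation}
Let $H=\sum_{m\ge1}H_mw^m\in M_d(B)[[w]]$ with $\|H_m\|\le\vep\theta^m$ and $C'\vep<1$. Then the formal solution $Y=1+\sum_{m\ge1}Y_mw^m$ of
$$w\,dY/dw+\Lambda Y-Y\Lambda=HY$$
converges on $|w|\le1$, and $\|Y-1\|\le C'\vep$ there.
\end{lemma}

\begin{proof}
The $(i,j)$ entry of $Y_m$ is that of $\sum_{l\ge1}H_lY_{m-l}$ divided by $m+\alpha_i-\alpha_j$. Put $v_m=\max_{i,j}v_p(m+\alpha_i-\alpha_j)$. By induction,
$$\|Y_m\|\le\max\ \vep^k\theta^mp^{v_{m_1}+\dots+v_{m_k}},$$
the maximum being over chains $0<m_1<\dots<m_k=m$. The number of $m'\le m$ with $v_{m'}\ge h$ is zero if $p^h>Cm$, and otherwise is at most $d^2(m/p^h+1)\le d^2(C+1)m/p^h$. So for every $h_0\ge0$,
$$v_{m_1}+\dots+v_{m_k}\le kh_0+d^2(C+1)mp^{-h_0}.$$
Choose $h_0$ so that $\theta'=\theta p^{d^2(C+1)p^{-h_0}}<1$, and put $C'=p^{h_0}$. Then $\|Y_m\|\le C'\vep\theta'^m$.
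\end{proof}

We recall some facts on $(\varphi,\Gamma)$-modules from \cite{Be1}. Let $L/K$ be a finite Galois extension, $L_\infty=L(\mu_{p^\infty})$ and $H_L=G_{L_\infty}$. Let $F$ be the maximal unramified extension of $\Q_p$ in $L_\infty$, and put $q=p^{[F:\Q_p]}$ and $\Phi=\varphi^{[F:\Q_p]}$. Choose $z\in\mathbf A_L^\dagger$ lifting a uniformiser of the field of norms of $L_\infty$. Then $\mathbf B_L^\dagger$ is a ring of analytic functions over $F$ on annuli $r_0\le|z|<1$.

A representation $\rho$ gives a vector bundle $D(\rho)=D_L^\dagger(\rho)$ of rank $d$ on such an annulus; we extend scalars along a fixed embedding $F\to\Qpb$. It carries commuting semilinear actions of $\Phi$ and $P$, with $\Phi^*D(\rho)\cong D(\rho)$. The Lie algebra of $\mathrm{Gal}(L_\infty/L)$ acts on it by a connection $\nabla$, which commutes with both.

Write $|\cdot|_r$ for the Gauss norm of radius $r$. For all $r$ close to $1$,
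\begin{equation}\label{move}
|g(z)/z-1|_r\le r\quad(g\in P),\qquad |\Phi(z)/z^q-1|_r\le|p|^{1/2}.
\end{equation}
Indeed these Laurent series have integral coefficients. Modulo $p$, the first ones are divisible by $z$ and the last one is zero. As $P$ is compact, they are uniformly bounded at some radius $r_1$. The inequalities follow, term by term, from the convexity of $\log|a_i|r^i$ in $\log r$ between $r_1$ and $1$.

Let $\mathbf C$ be a large complete algebraically closed extension of $\Qpb$. A point $a\in\mathbf C$ is \emph{generic of radius $r$} if $|h(a)|=|h|_r$ for all $h\in\Qpb[z]$. For such a point and $\lambda<1$, put
$$U(a)=\{|z/a-1|<1\},\qquad U(a,\lambda)=\{|z/a-1|\le\lambda\}.$$
These discs contain no algebraic point, so the functions $t$ and $\nabla z$ are units on them and $\nabla$ has no singularity there. By (\ref{move}), $P$ preserves $U(a,\lambda)$ if $\lambda\ge r$. It then acts linearly on the horizontal sections of $D(\rho)$ over this disc.

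\begin{lemma}\label{disc}
Let $\rho$ be de Rham. View $I\cap H_L$ as the inertia group of the field of norms of $L_\infty$, and let $\beta$ be the highest ramification break of its action on $\WD(\rho)$. Let $a$ be generic of radius $r$, with $r$ close enough to $1$.
\begin{itemize}
\item[(a)] If $D(\rho)$ has a horizontal basis on $U(a,\lambda)$, then $\lambda\le r^\beta$.
\item[(b)] If $\beta=0$, then $D(\rho)$ has a horizontal basis on $U(a)$, and $P$ acts on the horizontal sections as it does on $\WD(\rho)\otimes\mathbf C$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) After inverting $t$, $D(\rho)$ agrees with Berger's module $N_\dR(\rho)$. This is a quasi-unipotent differential module whose monodromy representation is $\WD(\rho)|_{I\cap H_L}$ (\cite[\S5]{Be1}, \cite{Be3}, \cite{Mar}). By the theorem of Matsuda, Tsuzuki and Crew (see \cite[Prop.~5.2.4]{Ke2}), its generic radius of convergence at radius $r$ is $r^{1+\beta}$ for $r$ close to $1$.

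(b) Choose a finite Galois extension $L'/K$, containing $L$, whose inertia group is the kernel of $I\cap G_L$ on $\WD(\rho)$. Then $\rho$ is semistable over $L'$, and $L'_\infty/L_\infty$ is tame because $\beta=0$. So $\mathbf B^\dagger_{L'}$ is obtained from $\mathbf B^\dagger_L$ by extending the constants and adjoining an $e$th root of a constant multiple of $z$, with $p\nmid e$.

Let $\pi=[\epsilon]-1$ be the usual cyclotomic variable. By \cite[Thm.~3.6, Prop.~3.7]{Be1}, a basis of $D_{\mathrm{st},L'}(\rho)$ is a horizontal basis of $D(\rho)$ over the Robba ring of $L'$ with $1/t$ and $\log\pi$ adjoined. For $r$ close to $1$, the finitely many series involved converge at radius $r$. On $U(a)$ the $e$th root has an analytic branch, $t$ is a unit, and we can send $\log\pi$ to $\log(\pi/\pi(a))$. These choices commute with $\nabla$. They commute with $P$, since $P$ multiplies the $e$th root and $\pi$ by $1$-units. This gives the required basis.
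\end{proof}

\subsection{Local constancy}

We now prove Theorem~\ref{wild}. If it fails, there are de Rham representations $\rho_n\equiv\rho\bmod p^n$, for $n\ge3$, none of which has the wild type of $\rho$. Let $\rho$ be defined over $E$, and $\rho_n$ over a finite extension $E_n$ of $E$. Let $S$ be the Banach algebra of sequences in $\prod_nE_n$ which converge to an element of $E$. As in \cite[\S1.2]{BCKL}, its residue fields are the $E_n$ and $E$, and the $\rho_n$ form a single continuous representation $G_K\to\GL_d(\OO_S)$.

Choose $L$ so that $\rho|_{G_L}$ is semistable and trivial modulo $12p$. By \cite[Prop.~4.2.8, Thm.~4.2.9]{BC}, the representation over $S$ has a free overconvergent $(\varphi,\Gamma)$-module over $L$, whose specialisations are the $D(\rho_n)$ and $D(\rho)$. Thus all these modules are defined on \emph{one} annulus. They have bases in which the matrices of $g\in P$ converge, uniformly in $g$, to the matrices for $D(\rho)$.

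Fix $r$ so close to $1$ that (\ref{move}) holds from $r$ on and that Lemma~\ref{disc}(b) applies to $\rho$. For $\gamma\in\mathrm{Gal}(L_\infty/L)$ close to $1$, the operator $\gamma-1$ is small on the module over $S$ at radius $r$, and $\nabla=\log\gamma/\log\chi(\gamma)$, with $\chi$ the cyclotomic character. So the matrices of $\nabla$ converge for $|\cdot|_r$ as well. Fix a generic point $a$ of radius $r$, and numbers in $p^\Q$ with
$$\max(r^{1/d},|p|^{1/2})<\lambda<\lambda'<1 .$$

Change all the bases by the matrix which makes the basis of $D(\rho)$ horizontal on $U(a)$. The connection matrices of the $D(\rho_n)$ then tend to $0$ on $U(a,\lambda')$. By Lemma~\ref{small} with $\Lambda=0$, for $n\gg0$ the module $D(\rho_n)$ has a horizontal basis on $U(a,\lambda)$, and these bases converge to that of $D(\rho)$. Let $R_n$ and $R\colon P\to\GL_d(\mathbf C)$ be the actions of $P$ in these bases. Then $R_n\to R$ uniformly on $P$, and $R\cong\WD(\rho)|_P$.

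We claim that $R_n\cong\WD(\rho_n)|_P$. Lemma~\ref{disc} applies to $\rho_n$ only at radii depending on $n$, so we use Frobenius. Choose points $a_j$, generic of radius $r_j=r^{1/q^j}$, with $a_0=a$ and $\Phi(a_j)=a_{j-1}$. Put $\lambda_j=\lambda^{1/q^j}$. By (\ref{move}) and $\lambda>|p|^{1/2}$, the map $\Phi$ sends $U(a_j,\lambda_j)$ into $U(a_{j-1},\lambda_{j-1})$. Pulling back by $\Phi^j$, we get a horizontal basis of $D(\rho_n)$ on $U(a_j,\lambda_j)$, on which $P$ acts by $R_n$.

Let $\beta_n$ be the break attached to $\rho_n$. For $j\gg0$, Lemma~\ref{disc}(a) gives $r_j^{\beta_n}\ge\lambda_j>r_j^{1/d}$, so $\beta_n<1/d$. By the Hasse--Arf theorem $\beta_n$ has denominator at most $d$, so $\beta_n=0$. (This use of Hasse--Arf is as in \cite[\S5.2]{Ke2}.) The claim now follows from Lemma~\ref{disc}(b) at the point $a_j$.

So $R_n$ and $R$ factor through finite $p$-groups, and all their eigenvalues are $p$-power roots of unity. Distinct such roots are at distance at least $|p|^{1/(p-1)}$ from each other. The characteristic polynomials of $R_n(g)$ converge to that of $R(g)$ uniformly in $g$. By continuity of roots they are equal to it, for all $g$, once $n\gg0$. Hence $R_n\cong R$, a contradiction. $\square$

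\medskip
\noindent{\bf Remark:} Tame inertia cannot be included. The crystalline characters $\chi^{p^n}$ of $G_{\Q_p}$ converge, for $p$ odd, to the Teichm\"uller character.

\section{Hypergeometric $(\varphi,\Gamma)$-modules}

In this section $K=\Q_p$, and the coefficient field $E$ is enlarged when necessary. The cyclotomic character has weight $1$.

\subsection{A fundamental annulus}

Let $T$ be the Lubin--Tate coordinate on the formal multiplicative group for which $\varphi(T)=pT+T^p$. Write $\Gamma=\mu_{p-1}\times\Gamma_1$ with $\Gamma_1=1+p\Z_p$; for $p=2$ this reads $\Gamma=\Gamma_1$. The group $\mu_{p-1}$ acts on $T$ by multiplication. Put
$$s=-T^{p-1}/p,\qquad\text{so that}\qquad\varphi(s)=p^{p-1}s(1-s)^{p-1}.$$
Taking invariants under $\mu_{p-1}$, we view $(\varphi,\Gamma)$-modules as $(\varphi,\Gamma_1)$-modules over the Robba ring $\cR$ of functions of $s$ on annuli with outer radius $p$. Apart from $s=0$, the zeros of $t$ are the fibres $\varphi^{-n}(1)$, $n\ge0$. Each fibre is one orbit of $\Gamma_1$.

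Fix $b\in p^\Q$ with $1<b<p^{(p-1)/p}$. Let $\cA$ be the annulus $p^{1-p}b^p\le|s|\le b$, with inner circle $\cA_-$ and outer circle $\cA_+$. It contains $s=1$, and $\varphi$ maps $\cA_+$ onto $\cA_-$. The iterated preimages of $\cA$ reach out to $|s|=p$ and meet only along their boundary circles. So a $\Gamma_1$-equivariant bundle $D$ on $\cA$, with an equivariant isomorphism $\varphi^*(D|_{\cA_-})\cong D|_{\cA_+}$, defines a $(\varphi,\Gamma)$-module by gluing.

For $\gamma\in\Gamma_1$, the series $\gamma(s)/s$ lies in $\Z_p[[ps]]$, has constant term $1$ modulo $p$, and takes the value $1$ at $s=1$. So $\gamma(s)=s+s(1-s)h$ with $h\in p\Z_p[[ps]]$. Equivalently,
$$\gamma(s)=\frac{s(1+\xi_\gamma)}{1+s\xi_\gamma},\qquad\xi_\gamma=\frac h{1-sh},\qquad|\xi_\gamma|\le|p|\ \text{ on }\cA .$$
Let $D$ be a bundle on $\cA$ with a connection having a simple pole at $s=1$, and put $\Theta=s(1-s)\nabla_{d/ds}$. The Taylor series
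\begin{equation}\label{taylor}
\sum_{m\ge0}\xi^m\binom{\Theta}{m}
\end{equation}
is parallel transport along $s\mapsto s(1+\xi)/(1+s\xi)$. If it converges for $|\xi|\le|p|$, then putting $\xi=\xi_\gamma$ defines a continuous semilinear action of $\Gamma_1$ on $D$. (This way of passing from a connection to a group action is familiar from confluence; see \cite{Pu}.) Horizontal sections are invariant. As $1-s$ is a unit times $t$ near $s=1$, the Sen weights are the eigenvalues of the residue at $s=1$.

\subsection{The normal form}

A \emph{datum} consists of $\alpha_1,\alpha_2,\beta_1,\beta_2\in\Z_{(p)}$, of $c,c'\in E$ and of $\lambda_1,\lambda_2\in E^\times$, such that
$$\alpha_1-\alpha_2\notin\Z,\qquad m_1:=p\alpha_1-\beta_2\in\Z,\qquad m_2:=p\alpha_2-\beta_1\in\Z .$$
Then also $\beta_1-\beta_2\notin\Z$. Put $h_i=\beta_i-\alpha_i$. On the trivial bundle with basis $u_1,u_2$ consider the hypergeometric connection
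$$\nabla_{d/ds}=\frac d{ds}+\frac{A_0}s+\frac{A_1}{s-1},\qquad
A_0=\begin{pmatrix}\alpha_1&-c\\0&\alpha_2\end{pmatrix},\quad
A_1=\begin{pmatrix}h_1&c\\c'&h_2\end{pmatrix}.$$
The matrix $A_\infty=A_0+A_1$ is lower triangular with diagonal $\beta_1,\beta_2$. There are unique formal bases $e_i^-$ at $s=0$ and $e_i^+$ at $s=\infty$ with
$$s\nabla_{d/ds}e_i^-=\alpha_ie_i^-,\qquad s\nabla_{d/ds}e_i^+=\beta_ie_i^+,$$
in which the $u_i$-coordinate of $e_i^\pm$ has constant term $1$.

Suppose that $e_i^\pm$ converge and form bases on $\cA_\pm$, and that (\ref{taylor}) converges for $|\xi|\le|p|$. Then $\Gamma_1$ multiplies $e_i^-$ by $(\gamma(s)/s)^{\alpha_i}$ and $e_i^+$ by $(\gamma(s)/s)^{\beta_i}$. Put
\begin{equation}\label{glue}
\begin{aligned}
\varphi(e_1^-)&=\lambda_1s^{m_1}(1-1/s)^{(p-1)\alpha_1}e_2^+,\\
\varphi(e_2^-)&=\lambda_2s^{m_2}(1-1/s)^{(p-1)\alpha_2}e_1^+ .
\end{aligned}
\end{equation}
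Since $\varphi(s)$ is a constant times $s^p(1-1/s)^{p-1}$, this is horizontal and commutes with $\Gamma_1$. So the datum defines a $(\varphi,\Gamma)$-module.

For an integer $k\ge1$, we call a datum \emph{de Rham of weight $k$} if $c'=0$, $h_1=0$ and $h_2=-k$. We call a two-dimensional representation $V$ \emph{tame supercuspidal of weight $k$} if it is tamely semistable, has weights $0,-k$, and $\WD(V)$ is irreducible.

\begin{prop}\label{normal}
{\rm(a)} Every de Rham datum defines a $(\varphi,\Gamma)$-module.

{\rm(b)} A representation $V$ is tame supercuspidal of weight $k$ if and only if $D_\rig(V)$ is defined by a de Rham datum of weight $k$.

{\rm(c)} The other entries of a de Rham datum being fixed, $V$ determines $(c,\lambda_2)$. If $c=0$, then $V$ is induced from a character of $G_{\Q_{p^2}}$.
\end{prop}

\begin{proof}
(a) Let $M$ be the bundle on $\cA$ with basis $e_1,e_2$ and $s\nabla_{d/ds}e_i=\alpha_ie_i$. For $c_0\in E$, let $Q$ be the Taylor polynomial of degree $<k$ of $c_0s^{\alpha_2-\alpha_1}$ at $s=1$. Put
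$$u_1=e_1,\qquad u_2=(s-1)^{-k}(e_2+Qe_1).$$
These span the modification $M+(s-1)^{-k}\ell$ of $M$ at $s=1$, where $\ell$ is the germ of the horizontal line through $e_2+c_0e_1$. The polynomial $sQ'+(\alpha_1-\alpha_2)Q$ has degree $<k$ and vanishes to order $k-1$ at $1$. So it equals $c(s-1)^{k-1}$, with
$$c=(\alpha_1-\alpha_2+k-1)\binom{\alpha_2-\alpha_1}{k-1}c_0 .$$
The coefficient of $c_0$ is not zero. Hence, in the basis $u_1,u_2$, the connection is that of a de Rham datum, and every $c$ occurs. We find
$$e_1^\pm=e_1,\qquad e_2^-=(-1)^ke_2,\qquad e_2^+=s^{-k}e_2 .$$
The series (\ref{taylor}) multiplies $e_i$ by $((1+\xi)/(1+s\xi))^{\alpha_i}$ and $(s-1)^{-k}$ by $(1+s\xi)^k$. So it converges for $|\xi|<1/b$ on $(s-1)^{-k}M$, and therefore on the closed $\Theta$-stable submodule spanned by $u_1,u_2$. This proves (a). Note that (\ref{glue}) makes $M$ into a $(\varphi,\Gamma)$-module too, and that the two modules agree after inverting $t$.

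(b) Let $e=p^2-1$ and $L=\Q_{p^2}((-p)^{1/e})$. The Robba ring $\cR_L$ is obtained from $\cR$ by extending the constants to $\Q_{p^2}$ and adjoining an $e$th root $\sigma$ of a constant multiple of $s$. Inertia acts by $g(\sigma)=\omega(g)(g(s)/s)^{1/e}\sigma$, where $\omega$ is a tame character of order $e$.

For a de Rham datum we have $\alpha_2\equiv p\alpha_1$ and $\alpha_1\equiv p\alpha_2$ modulo $\Z$. So $e\alpha_i\in\Z$, and the $\sigma^{-e\alpha_i}e_i$ form a basis of $M\otimes\cR_L$ fixed by $G_L$. Thus $V$ is crystalline over $L$ with $N_\dR(V)=M$, and its inertial type is $\omega^j\oplus\omega^{pj}$ for some $j$. The two characters differ as $\alpha_1-\alpha_2\notin\Z$, so $\WD(V)$ is irreducible.

Conversely, let $V$ be tame supercuspidal. Its inertial type has this form, so $V$ is crystalline over $L$. By \cite{Be3}, $M=N_\dR(V)$ is obtained from $D_{\mathrm{cris},L}(V)\otimes\cR_L$ by Galois descent. It therefore has a basis $e_1,e_2$ as above, each vector being a power of $\sigma$ times an eigenvector of inertia. Its Frobenius is horizontal. As $p\alpha_i-\alpha_i\notin\Z$, it is given by (\ref{glue}) for some constants $\lambda_i$.

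At each zero $y$ of $t$ near the boundary, $D_\rig(V)=M+t^{-k}\ell_y$ for a horizontal line $\ell_y$. Choose one such $y\in\varphi^{-n}(1)$. As $\varphi^n$ is \'etale at $y$, the line $\ell_y$ is the pull-back of a horizontal line $\ell$ at $s=1$. Exchanging the indices if necessary, $\ell$ passes through some $e_2+c_0e_1$. The module of the resulting datum agrees with $D_\rig(V)$ at $y$. Using $\Gamma_1$ and $\varphi$, it agrees with it at all zeros of $t$ near the boundary, so the two are equal.

(c) An isomorphism between two such modules induces a horizontal automorphism of $M=N_\dR$. This is a constant diagonal matrix, since $\alpha_1-\alpha_2\notin\Z$. As $\lambda_1$ is fixed, the first line of (\ref{glue}) shows that it is scalar. So $\lambda_2$ and $\ell$ are determined. If $c=0$, then $\mathrm{diag}(1,-1)$ preserves $\ell$ and anticommutes with $\varphi$. So $V$ is isomorphic to its unramified quadratic twist, and being irreducible it is induced.
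\end{proof}

\subsection{Moving the exponents}\label{moving}

Fix a tame supercuspidal $V$ and a de Rham datum of weight $k$ for it. Let $z=(c,\lambda_2)$ vary in a small closed polydisc $Z$ around its given value $z_0$. This gives a family of de Rham data over $Z$. We approximate this family in two ways, keeping $m_1$, $m_2$ and $\lambda_1$ fixed, so that the $\beta_i$ are determined by the $\alpha_i$.

\smallskip
(A) Replace $(\alpha_1,\alpha_2)$ by $(\alpha_1-p^{n+1},\alpha_2-p^n)$ and keep $c'=0$. The new data are de Rham of weight $k_n=k+(p^2-1)p^n$.

\smallskip
(B) Suppose that $c\ne0$ on $Z$. Choose integers $a_n$ tending to $\alpha_1$ in $\Z_p$ and to $-\infty$ in $\mathbb R$, and put $\vep_n=a_n-\alpha_1$. Replace $\alpha_i$ by $\alpha_i+\vep_n$. Then $h_1=(p-1)\vep_n$ and $h_2=-k+(p-1)\vep_n$. Put $c'=h_1h_2/c$, so that $\det A_1=0$.

\smallskip
In both cases the entries of the data converge uniformly on $Z$. Moreover $(\alpha_1,\alpha_2)$ and $(\beta_1,\beta_2)$ satisfy (\ref{dio}) with a constant independent of $n$. To see this, note that a non-integral $\nu\in\Z_{(p)}$ satisfies $|m+\nu|\ge1/(Cm)$ for some $C$, by the size of the numerator of $m+\nu$. In case (B) the differences of exponents do not change. In case (A) they have the form $\nu+up^n$ for a fixed integer $u$. If $Cm<p^n$ then $|m+\nu+up^n|=|m+\nu|$. If not, the numerator of $m+\nu+up^n$ is $O(m)$.

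\begin{prop}\label{family}
In either case, if $Z$ is small enough and $n\gg0$, these data define $(\varphi,\Gamma)$-modules. There are continuous representations $\rho_\infty,\rho_n\colon G_{\Q_p}\to\GL_2(\OO(Z))$ whose specialisations at $z$ correspond to the original datum and to the $n$th datum at $z$. Moreover $\rho_n\to\rho_\infty$ uniformly.
\end{prop}

\begin{proof}
Write the $n$th connection in the basis $e_i^-$ of the original family, on a disc $|s|\le r<1$ slightly larger than the one bounded by $\cA_-$. It is $s\,d/ds+\mathrm{diag}(\alpha_1,\alpha_2)$ plus a matrix tending to $0$. After a constant conjugation tending to $1$, which diagonalises the residue, Lemma~\ref{small} applies with $B=\OO(Z)$. So the $n$th bases $e_i^-$ converge on $\cA_-$ and tend to the original ones. The same holds for $e_i^+$, using the variable $1/s$.

Let $Y_n(\xi)$ and $Y(\xi)$ be the series (\ref{taylor}) for the operators $\Theta_n$ and $\Theta$. Their coefficients lie in the Banach algebra of operators on the sections over $Z\times\cA$. We saw that $Y$ converges for $|\xi|<1/b$, and it is invertible there. As $(1+\xi)\,dY_n/d\xi=\Theta_nY_n$, the series $W=Y^{-1}Y_n$ satisfies
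$$(1+\xi)\,dW/d\xi=Y^{-1}(\Theta_n-\Theta)Y\,W .$$
Since $|p|<1/b$, Lemma~\ref{small} with $d=1$ shows that $Y_n$ converges for $|\xi|\le|p|$ and tends to $Y$. So the data define $(\varphi,\Gamma)$-modules, and the matrices of $\varphi$ and $\gamma$ converge, uniformly in $\gamma$. Together they form one module $D_S$ over the Banach algebra $S$ of convergent sequences in $\OO(Z)$.

What remains is a variant of \cite[Thm.~0.2]{KL}. Pull $\cA$ back by a high power of $\varphi$. Let $\widetilde B$ and $\widetilde B_+$ be the rings of functions on the corresponding annulus, and on its outer circle, in the cover of the Fargues--Fontaine curve. The cohomology of the structure sheaf of that curve \cite{FF} gives an exact sequence of Banach spaces
$$0\to\Q_p\to\widetilde B\xrightarrow{\ \varphi-1\ }\widetilde B_+\to0 .$$
Choose a bounded linear section $\iota$ of $\varphi-1$. A basis of $V$ is a $\varphi$-invariant basis of $\widetilde B\otimes D_\rig(V)$. In this basis the Frobenius of $D_S$ has matrix $1+J$, where $J\in M_2(S\widehat\otimes\widetilde B_+)$ is as small as we like once we shrink $Z$ and drop finitely many $n$. The map $W\mapsto-\iota(J(1+\varphi W))$ is then a contraction, and its fixed point is small and satisfies $(1+J)\varphi(1+W)=1+W$.

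So $D_S$ has a $\varphi$-invariant basis over $S\widehat\otimes\widetilde B$. Its $\varphi$-invariants are thus free of rank $2$ over $S$, and $G_{\Q_p}$ acts on them continuously. This gives $\rho_n$ and $\rho_\infty$. Each specialisation of $D_S$ becomes trivial over the extended Robba ring, so it is \'etale \cite{Ke1}, and it is attached to the corresponding specialisation of this representation.
\end{proof}

We write $\cR(\delta)$ for the rank one module attached to a character $\delta$ of $\Q_p^\times$, and $x$ for the identity character.

\begin{prop}\label{tri}
In case {\rm(B)}, for $n\gg0$ and all $z\in Z$, there is an exact sequence
$$0\to\cR(\delta_1)\to D_\rig(\rho_{n,z})\to\cR(\delta_2)\to0$$
in which $\delta_1,\delta_2$ depend analytically on $z$, and $\delta_1$ is trivial on $\Z_p^\times$. The restriction of $\delta_2$ to $\Z_p^\times$ does not depend on $z$. It is not an integral power of $x$, but it is a limit of characters $x^{-k'}$ with integers $k'\to+\infty$.
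\end{prop}

\begin{proof}
All symbols now refer to the $n$th datum. Thus $\alpha_1$ and $\beta_2$ are integers, while $\alpha_2$ and $\beta_1$ are not. The integer $D_n=\alpha_1-\beta_2$ equals a constant minus $(p-1)\vep_n$, so it is positive for $n\gg0$.

We first find a horizontal section, by the classical count behind the reducibility of the hypergeometric equation. For a vector $v$ of polynomials of degree at most $D_n$, put
$$\mathcal Lv=(s-1)(s\nabla_{d/ds}-\alpha_1)v=(s-1)\bigl(sv'+(A_0-\alpha_1)v\bigr)+sA_1v .$$
This has degree at most $D_n+1$. Its value at $0$, its value at $1$ and its coefficient of $s^{D_n+1}$ lie in the images of $A_0-\alpha_1$, $A_1$ and $A_\infty-\beta_2$ respectively. These three matrices are singular. So $\mathcal L$ maps a space of dimension $2D_n+2$ to one of dimension at most $2(D_n+2)-3$, and it kills some $v\ne0$. Then $w=s^{-\alpha_1}v$ is horizontal, hence fixed by $\Gamma_1$.

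As $\alpha_2,\beta_1\notin\Z$, the horizontal sections on $\cA_-$ are the multiples of $s^{-\alpha_1}e_1^-$, and those on $\cA_+$ are the multiples of $s^{-\beta_2}e_2^+$. By (\ref{glue}), $\varphi(w)=\mu w$ on $\cA_+$ for a constant $\mu\ne0$. So $w$ extends to a $\Gamma$-invariant eigenvector of $\varphi$ in $D_\rig(\rho_{n,z})$.

The section $w$ can vanish only at $s=1$. If it vanishes there to order $j>0$, then $-j$ is an eigenvalue of $A_1$, so $j=-h_1-h_2=k-2(p-1)\vep_n$. For $n\gg0$ this exceeds $D_n$, which is impossible. So $w$ generates a saturated submodule $\cR(\delta_1)$, with $\delta_1$ unramified and $\delta_1(p)=\mu$. In the basis $cu_1,u_2$ the connection does not depend on $z$, so $\mu$ is analytic in $z$. Hence so is $\delta_2=\delta_1^{-1}\det\rho_{n,z}$.

The weight of $\delta_2$ is the constant $h_1+h_2\in\Z_p$, so $\delta_2|_{\Z_p^\times}$ does not depend on $z$. If it were a power of $x$, then $\cR(\delta_2)[1/t]$ would have a horizontal generator. But on $\varphi^{-i}(\cA_-)$ this quotient has exponent $p^i\alpha_2\notin\Z$, so it has none.

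Finally, $\det V$ restricted to $\Z_p^\times$ is $x^{-k}$ times a character of order prime to $p$, so it is a limit of characters $x^{-k'}$. For $n\gg0$, $\delta_2|_{\Z_p^\times}$ differs from it by a character close to $1$ with weight in $\Z_p$. Such a character is also a limit of powers of $x$. In these limits the exponents can be taken as negative as we like.
\end{proof}

\section{Approximation theorems for eigenforms}

For an eigenform $f$ of weight $k+1$, let $\rho_f$ be the representation of $G_\Q$ in which a geometric Frobenius at a good prime $\ell$ has trace $a_\ell(f)$. At $p$ it is de Rham with weights $0,-k$, and its Weil--Deligne representation matches the local component of $f$ \cite{Sa}. We say that \emph{$f_n$ converges to $f$} if $a_\ell(f_n)\to a_\ell(f)$ uniformly in the primes $\ell$ not dividing $p$ or the levels. By Cebotarev's theorem, this means that $\tr\rho_{f_n}\to\tr\rho_f$ uniformly.

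\begin{theorem}\label{main}
Let $f$ be a cuspidal newform of weight at least $2$ on $\Gamma_1(Np^r)$.
\begin{itemize}
\item[(i)] $f$ is a limit of eigenforms of level $N$ if and only if $\rho_f$ is tamely semistable at $p$.
\item[(ii)] $f$ is a limit of classical finite slope eigenforms of tame level $N$ if and only if wild inertia fixes a non-zero vector of $\WD(\rho_f|_{G_{\Q_p}})$.
\end{itemize}
The ``only if'' statements also hold in weight one, and when the tame level of the approximating forms is allowed to vary.
\end{theorem}

\begin{cor}
A newform of weight at least $2$ on $\Gamma_0(Np^r)$ is a limit of eigenforms of level $N$ if $r\le2$. If $r\ge3$, it is not even a limit of classical eigenforms of finite slope.
\end{cor}

\begin{proof}
The determinant of the Weil--Deligne representation is unramified. So wild inertia either acts trivially, and then $r\le2$, or fixes no non-zero vector, and then $r$ is $2$ plus a positive Swan conductor.
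\end{proof}

\subsection{The space of eigensystems}

Let $\mathbb T$ be the $p$-adic Hecke algebra, away from $Np$, of the modular forms on $\Gamma_1(N)$ of all weights \cite[\S2]{Em}. Let $X$ be the rigid generic fibre of $\mathrm{Spf}\,\mathbb T$. It carries a pseudo-representation of $G_\Q$, and so each point $y$ has a semisimple representation $\rho_y$. By a theorem of Katz, every eigenform of level $Np^r$ gives a point of $X$. Let $\Sigma\subset X$ be the set of points given by eigenforms of level $N$, and $\Sb$ its closure for the $p$-adic topology. We use two facts.

\smallskip
(X1) \emph{$X$ has dimension at least $3$ at every point.} Indeed, by the infinite fern of Gouv\^ea and Mazur \cite{GM}, every component of $\mathrm{Spec}\,\mathbb T$ has dimension at least $4$ \cite[Cor.~2.28]{Em}.

\smallskip
(X2) \emph{If $\rho_y|_{G_{\Q_p}}$ is irreducible and de Rham with weights $0,-k$, where $k\ge1$, then $y$ comes from a newform of weight $k+1$.} This is Pan's classicality theorem, which extends work of Emerton: $\rho_y$ occurs in completed cohomology by \cite[Cor.~6.3.6]{Pa1}, and \cite[Thm.~1.1.2]{Pa2} applies. The prime-to-$p$ level of the newform divides $N$, because conductors are semicontinuous and $\Sigma$ is Zariski dense. In particular $y\in\Sigma$ if $\rho_y$ is crystalline at $p$.

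\smallskip
We also need a rigid analytic form of Hurwitz's theorem.

\begin{lemma}\label{hurwitz}
Let $Y$ be an affinoid of dimension at least $m$ at a point $y$. Let $F\colon Y\to\mathbb A^m$ have an isolated zero at $y$, and let $F_n\to F$ uniformly. Then for $n\gg0$ the map $F_n$ has an isolated zero $y_n$, with $y_n\to y$.
\end{lemma}

\begin{proof}
There are arbitrarily small affinoid neighbourhoods $Y'$ of $y$ which $F$ maps finitely to a closed polydisc $B$ around $0$ \cite[\S3.1]{Bk}. Rescale $B$ to be the unit polydisc. For $n\gg0$, $F_n$ maps $Y'$ to $B$ with the same reduction as $F$, so it is finite \cite[6.3.5, Thm.~1]{BGR}. Its image is Zariski closed of dimension $m$, so it is all of $B$. Thus $F_n$ has a finite, non-empty set of zeros in $Y'$.
\end{proof}

\subsection{Supercuspidal points}

\begin{prop}\label{super}
Let $y_0\in X$ be such that $V=\rho_{y_0}|_{G_{\Q_p}}$ is tame supercuspidal of weight $k\ge1$. Then $y_0\in\Sb$.
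\end{prop}

\begin{proof}
The representation $V$ is absolutely irreducible and is not isomorphic to $V(1)$. So the space of two-dimensional pseudo-characters of $G_{\Q_p}$ \cite{Ch} is smooth of dimension $5$ at $V$. Choose $g_1,\dots,g_5\in G_{\Q_p}$ whose traces form local coordinates $\tau$ on it. Let $Y$ be a small affinoid neighbourhood of $y_0$. For a family $\rho$ of representations close to $V$, over a two-dimensional polydisc $Z$, put
$$F_\rho\colon Y\times Z\to\mathbb A^5,\qquad F_\rho(y,z)=\tau(\rho_y)-\tau(\rho_z).$$
Its zeros are the pairs with $\rho_y|_{G_{\Q_p}}\cong\rho_z$. By (X1), $Y\times Z$ has dimension at least $5$ at every point, so Lemma~\ref{hurwitz} applies at every isolated zero.

Choose a de Rham datum for $V$, and let $\rho_\infty$ be the family of Proposition~\ref{family}. Then $(y_0,z_0)$ is an isolated zero of $F_{\rho_\infty}$. Indeed, if $(y,z)$ is a zero, then by Proposition~\ref{normal}(b) and (X2) the point $y$ comes from a newform of weight $k+1$ and level dividing $Np^2$. There are finitely many of these, and $y$ determines $z$ by Proposition~\ref{normal}(c).

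\smallskip
\emph{Case 1: $c\ne0$.} Use the families (B). Lemma~\ref{hurwitz} gives isolated zeros $(y_n,z_n)$ of $F_{\rho_n}$ with $y_n\to y_0$. It suffices to show that $y_n\in\Sb$ for each large $n$. Fix $n$, and let $\delta(z)=(\delta_1,\delta_2)$ be as in Proposition~\ref{tri}.

By \cite[Thm.~0.2]{Co}, and Tate duality, if a character $\delta'$ is not an integral power of $x$ on $\Z_p^\times$, then $\cR(\delta')$ has $H^0=H^2=0$ and $\dim H^1=1$. This applies to $\delta_1\delta_2^{-1}$. By finiteness and base change for cohomology \cite[\S4.4]{KPX}, the same dimensions occur on an affinoid neighbourhood $\mathcal T$ of $\delta(z_n)$ in the space of pairs of characters, and the unique non-split extensions form a family over $\mathcal T$. As $\rho_{n,z}$ is irreducible, its extension is non-split, so it is the member of this family at $\delta(z)$. By \cite[Thm.~0.2]{KL}, after shrinking $\mathcal T$, the family comes from a family $\rho^{\mathcal T}$ of Galois representations.

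Choose characters $\eta_m\to1$, trivial on $p$, such that $\delta_2\eta_m=x^{-k'_m}$ on $\Z_p^\times$ with $k'_m\ge1$. On a small polydisc around $z_n$, the families $z\mapsto\rho^{\mathcal T}_{(\delta_1,\delta_2\eta_m)}$ converge uniformly to a family with the same traces as $\rho_n$. Their members are crystalline with weights $0,-k'_m$. Indeed both characters are crystalline and the submodule has the larger weight, so $H^1_f$ is non-zero and fills the line $H^1$ (see \cite[\S4]{Co}). Lemma~\ref{hurwitz} at $(y_n,z_n)$ now gives points of $X$ which tend to $y_n$ and are crystalline with these weights. By (X2) they lie in $\Sigma$.

\smallskip
\emph{Case 2: $c=0$.} Use the families (A). Lemma~\ref{hurwitz} gives zeros $(y_n,z_n)$ with $y_n\to y_0$, and $y_n$ is tame supercuspidal of weight $k_n$. If the coordinate $c$ of $z_n$ is non-zero for infinitely many $n$, we conclude by Case~1.

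Otherwise $\rho_{y_n}|_{G_{\Q_p}}=\mathrm{Ind}\,\psi_n$ for $n\gg0$, and $V=\mathrm{Ind}\,\psi$, by Proposition~\ref{normal}(c). Here $\psi_n$ and $\psi$ are characters of $\Q_{p^2}^\times$. We choose them with weights $(-k_n,0)$ and $(-k,0)$ at the two embeddings, and then $\psi_n\to\psi$. Work in an affinoid neighbourhood of $(y_0,\psi)$ in the product of $X$ with the space of characters. The Zariski closure of the points $(y_n,\psi_n)$ has an irreducible component $\mathcal C$ containing infinitely many of them, and hence also $(y_0,\psi)$.

At every point $(y,\psi')$ of $\mathcal C$ we have $\rho_y|_{G_{\Q_p}}=\mathrm{Ind}\,\psi'$, and the second weight of $\psi'$ is $0$. The first weight is not constant on $\mathcal C$. So in every neighbourhood of $(y_0,\psi)$ it takes all values close enough to $-k$. As $V$ is tamely semistable, $\psi$ is given on units by $u\mapsto u^{-k}[\bar u]^j$ for some $j$, where $[\bar u]$ is the Teichm\"uller representative. Take the value $-k'$, for a positive integer $k'$ which is $p$-adically close to $k$ and congruent to $k-j$ modulo $p^2-1$. On units, a character close to $\psi$ is determined by its weights, so $\psi'$ is $u\mapsto u^{-k'}$ there. Then $\mathrm{Ind}\,\psi'$ is crystalline, and $y\in\Sigma$ by (X2).
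\end{proof}

\subsection{Approximation theorems}

We now prove Theorem~\ref{main}. Suppose that $f_n\to f$. As $\rho_f$ is irreducible, Corollary~\ref{traces} shows that $f_n$ and $f$ have the same wild type at $p$ for $n\gg0$. If $f_n$ has level prime to $p$, this type is trivial. If $f_n$ has finite slope, its Weil--Deligne representation has a non-zero vector fixed by inertia. This proves the ``only if'' statements, and in particular Mazur's conjecture.

Conversely, suppose that wild inertia fixes a non-zero vector of $W=\WD(\rho_f|_{G_{\Q_p}})$. If $W$ is irreducible, then wild inertia acts trivially, since its invariants form a subrepresentation. Proposition~\ref{super} shows that $f$ is a limit of eigenforms of level $N$. Their $p$-stabilisations have finite slope, so both (i) and (ii) hold.

If $W$ is reducible, one of its two characters is tame. So $f$ has the eigenvalues of a twist $g\otimes\omega'$, where $g$ is a classical eigenform of finite slope and $\omega'$ has conductor dividing $p$. Coleman and Stein \cite[\S2]{CS} proved that such a twist is a limit of classical finite slope eigenforms $f_n$ of tame level $N$. This proves (ii).

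For (i), suppose moreover that $f$ is tamely semistable. By Corollary~\ref{traces}, so is $f_n$ for $n\gg0$. Its weight-character is therefore a limit of characters $x^{k'}$ with $k'\to+\infty$. The eigencurve is open over weight space and the slope is locally constant on it (\cite{CM}, \cite{Bu}). So $f_n$ is a limit of overconvergent eigenforms of weights $x^{k'}$ and constant slope. For $k'$ large these are classical \cite{Col}. They are old at $p$, since their slope is not $(k'-2)/2$. Hence $f_n\in\Sb$, and $f\in\Sb$. $\square$

\medskip
\noindent{\bf Remarks:}

1. Coleman and Stein ask that a form $f$ of infinite slope be approximated in its whole $q$-expansion. The criterion (ii) is the same for this notion. Only sufficiency in the supercuspidal case needs comment. Let $f_n\to f$ be newforms of level dividing $N$, and let $\ell\mid N$. For $n\gg0$, $\rho_{f_n}$ has the same Swan conductor at $\ell$ as $\rho_f$, and its inertia invariants have no larger dimension. Since its conductor divides $N$, the dimensions are equal. So the invariants converge, and $a_\ell(f_n)\to a_\ell(f)$. The weights tend to infinity, as there are finitely many forms of each weight. If we take the $p$-stabilisation of larger slope, then $a_p(f_n)\to0=a_p(f)$, and the $q$-expansions converge uniformly.

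2. In weight one the proof gives both (i) and (ii), except for sufficiency when $\rho_f|_{G_{\Q_p}}$ is tame and irreducible. We have not settled that case. Nor do we know whether every tamely semistable representation of higher dimension is a limit of crystalline representations of the same dimension.

\end{document}
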